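\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Definition}{Definition}
\newtheorem{Remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title[Hydrodynamic limit of the $q$-Whittaker particle system]{Hydrodynamic limit of the two-dimensional $q$-Whittaker particle system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a hydrodynamic limit for the driven two-dimensional $q$-Whittaker particle system on the torus, for every fixed $q\in[0,1)$. Under Euler scaling, the height function converges to the solution of $\partial_th=v(\nabla h)$ for as long as this solution is smooth. The speed $v$ is given explicitly through a linear integral equation. The initial law can be any local equilibrium. This covers all but an exponentially small fraction, in Gibbs weight, of the configurations near a given profile. For $q>0$ the dynamics is not monotone, so the comparison arguments used for other $(2+1)$-dimensional growth models do not apply. We use entropy instead, in a way that requires no classification of the Gibbs measures.
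\end{abstract}
\maketitle

\section{Introduction}

The most basic question about a stochastic growth model concerns its law of large numbers. If a flat interface of slope $\rho$ advances at speed $v(\rho)$, then a curved interface, observed on large scales of space and time, should solve
\begin{equation}\label{eq:HJ}
\partial_th=v(\nabla h).
\end{equation}
In $2+1$ dimensions this is known for only a few models; see the survey \cite{Ton2}.

We consider the $q$-Whittaker particle system, which was introduced by Borodin and Corwin \cite{BC} and put on the torus by Corwin and Toninelli \cite{CT}. It consists of interlacing rows of particles. Particle $p$ steps to the right at rate
$$
\frac{(1-q^{B_p})(1-q^{D_p+1})}{1-q^{C_p+1}},
$$
where $B_p,C_p,D_p$ measure the distances to its lower right, lower left and left neighbors. It carries along the particles stacked directly above it. The theorem of \cite{CT} is that an explicit Gibbs measure is stationary, and one of the motivations given there is the hydrodynamic theory that such knowledge might open up.

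Our main result, Theorem \ref{th:hydro}, provides this theory in the smooth regime. For every $q\in[0,1)$ and every smooth solution of \eqref{eq:HJ} with non-frozen slopes, the rescaled height function follows that solution if it starts in local equilibrium. The speed $v$ is given by \eqref{eq:sigmav}. Corollary \ref{cor:typical} restates the result for deterministic initial configurations.

For $q=0$ the model is that of Borodin and Ferrari \cite{BF}, who found its limit shape from a packed initial condition. Its stationary states were studied in \cite{Ton1}. General initial profiles were treated by Legras and Toninelli \cite{LeT}, and then for all times by Lerouvillois and Toninelli \cite{LrT}. These two works, like those on domino shuffling \cite{Zhang}, on the Gates--Westcott model \cite{Ler} and on deposition models \cite{Sep,Rez}, rest on monotonicity: ordered interfaces stay ordered. For $q>0$ this fails, because a particle slows down when its left neighbor advances. Gaussian limits of the model as $q\to1$ were obtained in \cite{BCT,BCF}. In that limit, a hydrodynamic equation for smooth profiles is stated as a conjecture in \cite[Section 3.2]{BCT}. We know of no earlier hydrodynamic limit from general profiles at fixed $q>0$.

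Our proof follows the entropy methods of Guo, Papanicolaou and Varadhan \cite{GPV} and Yau \cite{Yau}, in a form close to Dafermos' weak--strong uniqueness argument \cite{Daf}. There are three obstacles.

First, smooth solutions of \eqref{eq:HJ} must conserve the total surface tension. This requires an identity between the Hessians of $v$ and of the surface tension $\sigma$. Relations of this kind appear in \cite{TV,RS,BT,KP}. We compute $\sigma$ and $v$ by standard means, namely the Bethe ansatz for $q$-bosons \cite{BIK,vD,Korff} and counting arguments in the style of \cite{CKP}, and then check the identity.

Second, one must show that the interface locally grows at speed $v$. The usual route is to classify the translation invariant Gibbs measures. Here the interaction is not ferromagnetic and we have no such classification. We use instead the fact that, in a stationary version of the process on a cylinder, the number of jumps in a row is exactly Poisson. The resulting concentration is strong enough to be transferred to every local Gibbs state.

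Third, a jump can move arbitrarily many particles. As a result $v$ blows up on one side of the set of slopes while $\sigma$ stays bounded, so entropy does not control the current. The energy current causes a similar difficulty in \cite{OVY}, where the dynamics is modified to avoid it. We keep the dynamics and replace the height by an upper envelope whose current is bounded.

The theorem says nothing after the first singularity of \eqref{eq:HJ}, or about the exponentially rare initial configurations that it excludes. Both questions remain open for $q>0$. For $q=0$ the results of \cite{LrT} are stronger than ours.

\subsubsection*{Outline}
Section \ref{sec:model} describes the model in terms of height functions, and Section \ref{sec:speed} introduces $\sigma$ and $v$. Section \ref{sec:hydro} states the main theorem and derives it from two propositions. Section \ref{sec:cyl} treats the process on a cylinder. The two propositions are proved in Sections \ref{sec:count} and \ref{sec:local}.

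\section{State space, Gibbs measure and dynamics}\label{sec:model}

\subsection{Particles and heights}
Row $y\in\Z$ carries particles at integer positions $x_p(y)$, $p\in\Z$, with
$$x_p(y-1)\le x_p(y)<x_{p+1}(y-1).$$
As in \cite{CT}, we attach to particle $p$ of row $y$ the non-negative integers
\begin{align*}
A_p&=x_{p+1}(y)-x_p(y)-1, & B_p&=x_{p+1}(y-1)-x_p(y)-1,\\
C_p&=x_p(y)-x_p(y-1), & D_p&=x_p(y)-x_{p-1}(y)-1 .
\end{align*}
For $z=(z_1,z_2)\in\Z^2$ set $H(z)=-\max\{p:x_p(z_2)\le -z_1\}$. The site $z$ thus stands for position $-z_1$ on row $z_2$, and $H$ increases when particles move right. There is a particle at $z$ exactly when $H(z+e_1)=H(z)+1$. Interlacing becomes
\begin{equation}\label{eq:height}
H(z+e)-H(z)\in\{0,1\}\qquad\text{for } e\in\{e_1,e_2,e_1+e_2\}.
\end{equation}

A \emph{height function} is any integer-valued function, on $\Z^2$ or on a rectangle, that satisfies \eqref{eq:height}. In this generality the distances above may be infinite. Height functions are stable under maximum and minimum. Also, $\lfloor f\rfloor$ is a height function whenever the increments of $f$ along the three vectors in \eqref{eq:height} lie in $[0,1]$. Let $\Omega$ be the compact space of height functions on $\Z^2$ modulo constants. Macroscopic slopes lie in the closure $\overline\cT$ of
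$$\cT=\{\rho:\ \rho_1>0,\ \rho_2>0,\ \rho_1+\rho_2<1\}.$$

Let $H^\ell(z)$ be the average of $H$ over $z+[0,\ell)^2$, so that $0\le H^\ell-H\le\ell$. The \emph{local slope} $\rho^\ell(z)$ has components $\rho^\ell_i(z)=H^\ell(z+e_i)-H^\ell(z)$.

\subsection{Gibbs measure and dynamics}
Fix $q\in[0,1)$ and write $(q)_n=(1-q)\cdots(1-q^n)$. If $z$ carries a particle with distances $B,C,D$, put
$$
u(z,H)=\log\frac{(q)_{B+C}}{(q)_B(q)_C},\qquad r(z,H)=\frac{(1-q^B)(1-q^{D+1})}{1-q^{C+1}},
$$
with the convention $0^0=1$. Otherwise put $u=r=0$. The following properties are immediate:
\begin{itemize}
\item $0\le u\le-\log(q)_\infty$, and $u=0$ unless $B,C\ge1$;
\item $r\le1/(1-q)$, and $r\ge1-q$ if $B\ge1$, since $D\ge C$;
\item $u$ and $r$ depend only on rows $z_2$ and $z_2-1$, and they change by $O(\bar q^{\,k})$ if $H$ is modified at distance at least $k$ from $z$, where $\bar q=\max(q,\frac12)$.
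\end{itemize}

Let $\Omega_N\subset\Omega$ consist of the $H$ with $H(z+Ne_i)=H(z)+m_i$ for $i=1,2$, where $m_1\ge2$, $m_2\ge1$ and $m_1+m_2<N$. This is the state space of \cite{CT} on the $N\times N$ torus. We take all row parameters $a_k$ of \cite{CT} equal to $1$. The Gibbs measure $\pi$ on $\Omega_N$ is proportional to
$$w(H)=\exp\sum_{z\in[0,N)^2}u(z,H).$$
At rate $r(z,H)$ the process $(H_t)$ jumps from $H$ to $H^z$, which is obtained by the replacement
$$
H(z+je_2)\longrightarrow\max\{H(z+je_2),\,H(z)+1\},\qquad j\ge0,
$$
performed at $z$ and at all its periodic copies. By \cite[Theorem 1]{CT}, $\pi$ is stationary for the process modulo constants.

The \emph{free energy} of a law $\mu$ on $\Omega_N$ is
$$\cF(\mu)=\sum_H\mu(H)\log\frac{\mu(H)}{w(H)}.$$
It differs by a constant from the relative entropy with respect to $\pi$. Hence it does not increase in time.

\section{Surface tension and speed of growth}\label{sec:speed}

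For $\Theta\in(0,\pi)$ define
$$
P(\theta)=\frac1{2\pi}\,\frac{1-q^2}{1-2q\cos\theta+q^2},\qquad (\mathsf Pf)(\theta)=\int_{-\Theta}^{\Theta}P(\theta-\theta')f(\theta')\,d\theta'.
$$
The operator $\mathsf P$ has norm less than $1$ on bounded functions. Set
$$
f^\sharp=(1-\mathsf P)^{-1}f,\qquad \chi=1^\sharp,\qquad \langle f\rangle=\frac1{2\pi}\int_{-\Theta}^\Theta f\chi=\frac1{2\pi}\int_{-\Theta}^\Theta f^\sharp .
$$
We use $b=\langle1\rangle$ as a parameter in place of $\Theta$, and let $F(b,\xi)=\langle\log|1+e^{\xi+i\theta}|\rangle$ for $\xi\in\mathbb R$. Given $\rho\in\cT$, determine $b$ and $\xi=\xi(\rho)$ by
$$b=1/\rho_1-1,\qquad \partial_\xi F(b,\xi)=\rho_2/\rho_1,$$
and define
\begin{equation}\label{eq:sigmav}
\sigma(\rho)=\xi\rho_2-\rho_1F(b,\xi),\qquad v(\rho)=(1-q)\,\rho_1\,e^{-\xi}\,\langle\cos\theta\rangle .
\end{equation}

\begin{Remark}
For $q=0$ one finds $\Theta=\pi(1-\rho_1)$ and
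$$v(\rho)=\frac{\sin(\pi\rho_1)\sin(\pi(\rho_1+\rho_2))}{\pi\sin(\pi\rho_2)},$$
which is the speed of \cite{BF} in our coordinates.
\end{Remark}

\begin{Lemma}\label{lem:hess}
The functions $\sigma$ and $v$ are well defined and smooth on $\cT$, and $\partial_2\sigma=\xi$. The Hessian of $\sigma$ is positive definite, and
\begin{equation}\label{eq:hess}
\sigma_{22}v_{11}-2\sigma_{12}v_{12}+\sigma_{11}v_{22}=0 .
\end{equation}
\end{Lemma}

\begin{proof}
All integrals are over $[-\Theta,\Theta]$. Put $\chi_*=\chi(\Theta)$ and $k(\theta)=P(\theta-\Theta)+P(\theta+\Theta)$. Then $\int k^\sharp=\int k\chi=2(\chi_*-1)$.

Let $f$ be smooth and even on $(-\pi,\pi)$. Differentiating $f^\sharp=f+\mathsf Pf^\sharp$ in $\Theta$ gives $\partial_\Theta f^\sharp=f^\sharp(\Theta)k^\sharp$, whence $d\langle f\rangle/d\Theta=\chi_*f^\sharp(\Theta)/\pi$. In particular $db/d\Theta=\chi_*^2/\pi$. Since $\chi\to\infty$ uniformly as $\Theta\to\pi$, the map $\Theta\mapsto b$ is a diffeomorphism onto $(0,\infty)$.

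Let $m=d\langle f\rangle/db=f^\sharp(\Theta)/\chi_*$. The function $\phi=(f-m)^\sharp$ vanishes at $\pm\Theta$. Integration by parts therefore gives $\phi'=(f')^\sharp$ and $\phi''=(f'')^\sharp-\phi'(\Theta)k^\sharp$. Integrating the last identity, we get
\begin{equation}\label{eq:fpp}
\pi\langle f''\rangle=\chi_*\,(f')^\sharp(\Theta).
\end{equation}
Differentiating $\phi(\Theta)=0$ in $\Theta$ gives $\chi_*\,dm/d\Theta=\phi'(\Theta)$. Altogether,
$$d^2\langle f\rangle/db^2=\pi^2\chi_*^{-4}\langle f''\rangle .$$
The functions $\log|1+e^{\xi+i\theta}|$ and $e^{-\xi}\cos\theta$ are harmonic in $(\xi,\theta)$. Hence $F$ and $\hat v=(1-q)e^{-\xi}\langle\cos\theta\rangle$ are annihilated by
$$\mathcal D=\partial_b^2+\pi^2\chi_*^{-4}\partial_\xi^2 .$$

Since $P(\theta-\theta')\ge P(\theta+\theta')$ for $\theta,\theta'\in[0,\pi]$, the operator $\mathsf P$ preserves the cone of odd functions that are non-negative on $(0,\pi)$. For $f=\log|1+e^{\xi+i\theta}|$ we have $f'<0$ on $(0,\pi)$. So \eqref{eq:fpp} gives $F_{\xi\xi}=-\langle f''\rangle>0$, and then $F_{bb}<0$. As $\xi$ runs over $\mathbb R$, the variable $\beta=F_\xi$ increases from $0$ to $b$. Thus $\xi(\rho)$ is well defined and smooth.

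In the variables $(b,\beta)$, the function $\hat\sigma=\xi\beta-F$ satisfies $\hat\sigma_\beta=\xi$ and has the positive definite Hessian
$$
\frac1{F_{\xi\xi}}\begin{pmatrix}F_{b\xi}^2-F_{bb}F_{\xi\xi}&-F_{b\xi}\\-F_{b\xi}&1\end{pmatrix}.
$$
The operator $\mathcal D$ annihilates $b$ and $\beta$, so the chain rule gives
$$0=\mathcal D\hat v=F_{\xi\xi}\,(\hat\sigma_{\beta\beta}\hat v_{bb}-2\hat\sigma_{b\beta}\hat v_{b\beta}+\hat\sigma_{bb}\hat v_{\beta\beta}).$$
Finally, $\sigma=\rho_1\hat\sigma$ and $v=\rho_1\hat v$, with $(b,\beta)=(1/\rho_1-1,\rho_2/\rho_1)$. For any function $\hat f$ of $(b,\beta)$, the Hessian of $\rho_1\hat f$ in $\rho$ is $\rho_1\mathsf J^{T}\hat f''\mathsf J$, where $\mathsf J$ is the Jacobian of this change of variables. The claims follow.
\end{proof}

\begin{Lemma}\label{lem:pde}
Let $h\in C^3(\mathbb R^2\times[0,t_*])$ solve \eqref{eq:HJ}, with $\nabla h$ $\Z^2$-periodic and valued in $\cT$. Put $g=\dv\big(\nabla\sigma(\nabla h)\big)$. Then
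$$
\partial_tg=\dv\big(g\,\nabla v(\nabla h)\big),\qquad \frac d{dt}\int_{[0,1]^2}\sigma(\nabla h)=0 .
$$
\end{Lemma}

\begin{proof}
Let $X=\nabla\sigma(\nabla h)$ and $Y=\nabla v(\nabla h)$. Then $\partial_tX=(Y\cdot\nabla)X$, so
$$\dv(gY)-\partial_tg=\tr DX\,\tr DY-\tr(DX\,DY).$$
The right side is the mixed determinant of $DX=\sigma''D^2h$ and $DY=v''D^2h$. It equals $\det D^2h$ times the left side of \eqref{eq:hess}, so it vanishes.

The derivative of the integral is $-\int a_{ij}(\nabla h)\partial_{ij}h$, where $a_{ij}=v\sigma_{ij}$. The expression $\partial_{22}a_{11}-2\partial_{12}a_{12}+\partial_{11}a_{22}$ is again the left side of \eqref{eq:hess}. By Saint-Venant's criterion, $a$ is the symmetric part of the Jacobian of a vector field $\Phi$ on $\cT$. Hence $a_{ij}\partial_{ij}h=\dv\Phi(\nabla h)$, and its integral is zero.
\end{proof}

\section{Hydrodynamic limit}\label{sec:hydro}

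We write $\av$ for the average over $z\in[0,N)^2\cap\Z^2$.

\begin{Definition}
Let $h_0$ be a $C^2$ function whose gradient is $\Z^2$-periodic and valued in $\cT$, and suppose $m_i/N\to\int_{[0,1]^2}\partial_ih_0$. Random height functions $H$, with laws $\mu_N$ on $\Omega_N$ modulo constants, form a \emph{local equilibrium with profile $h_0$} if
$$
\max_{z\in[0,N]^2}|H(z)/N-h_0(z/N)|\to0\ \text{ in probability},\qquad \limsup_{N\to\infty}\frac{\cF(\mu_N)}{N^2}\le\int_{[0,1]^2}\sigma(\nabla h_0).
$$
\end{Definition}

Our main result is the following.

\begin{Theorem}\label{th:hydro}
Let $q\in[0,1)$ and let $h$ be as in Lemma \ref{lem:pde}. If $H_0$ is a local equilibrium with profile $h(\cdot,0)$, then
\begin{equation}\label{eq:main}
\sup_{t\le t_*}\ \max_{z\in[0,N]^2}\Big|\frac{H_{Nt}(z)}N-h\Big(\frac zN,t\Big)\Big|\longrightarrow0\quad\text{in probability.}
\end{equation}
For each $t\le t_*$, $H_{Nt}$ is a local equilibrium with profile $h(\cdot,t)$. Moreover, the local slopes at time $Nt$ satisfy
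$$
\lim_{\ell\to\infty}\limsup_{N\to\infty}\ \sup_{t\le t_*}\ \E\av|\rho^\ell(z)-\nabla h(z/N,t)|^2=0 .
$$
\end{Theorem}

Assume from now on that $h(0,0)=0$. Let $\mathcal O_\delta$ be the set of $H\in\Omega_N$ that, once normalized by $H(0)=0$, satisfy $|H(z)/N-h(z/N,0)|\le\delta$ on $[0,N]^2$.

\begin{Corollary}\label{cor:typical}
Fix $\epsilon>0$. Call an initial configuration bad if, starting from it, the left side of \eqref{eq:main} exceeds $\epsilon$ with probability greater than $\epsilon$. There is $\gamma>0$ such that, for every $\delta\in(0,\gamma]$ and all large $N$,
$$\pi(\text{bad}\mid\mathcal O_\delta)\le e^{-\gamma N^2}.$$
\end{Corollary}

\begin{Remark}
For a smooth initial profile, the method of characteristics gives a smooth solution until characteristics cross. Local equilibria exist by Proposition \ref{pr:free}(b) below: one can take $\pi(\cdot\mid\mathcal O_{\delta_N})$ with $\delta_N\to0$ slowly.
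\end{Remark}

The proof rests on two propositions. The first is static.

\begin{Proposition}\label{pr:free}
Let $\cK\subset\cT$ be compact. There are constants $c_0,K>0$ and a sequence $\epsilon_\ell\to0$ such that the following holds with
$$\Psi(\rho,\bar\rho)=\sigma(\bar\rho)+\nabla\sigma(\bar\rho)\cdot(\rho-\bar\rho)+c_0|\rho-\bar\rho|^2.$$

\noindent{\rm(a)} For every law $\mu$ on $\Omega_N$ and every function $\bar\rho:[0,N)^2\to\cK$,
$$N^{-2}\cF(\mu)\ge\E_\mu\av\Psi(\rho^\ell(z),\bar\rho(z))-\epsilon_\ell-K\ell/N .$$

\noindent{\rm(b)} For every $\delta>0$, $\ \liminf_N N^{-2}\log\sum_{H\in\mathcal O_\delta}w(H)\ge-\int_{[0,1]^2}\sigma(\nabla h(\cdot,0))$.
\end{Proposition}

To state the second, fix $\alpha\in(0,1)$ with $m_2\ge2\alpha N$, and define the \emph{envelope} $\Lambda$ and the excess $G$ by
$$
\Lambda(z)=\log\sum_{j\ge0}e^{H(z-je_2)+\alpha j},\qquad G(z)=\Lambda(z)-H(z).
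$$
Since $m_2\ge2\alpha N$, we have
\begin{equation}\label{eq:G}
0\le G(z)\le-\log(1-e^{-\alpha})+\max_{0\le j\le N}\big[H(z-je_2)-H(z)+2\alpha j\big].
\end{equation}

\begin{Lemma}\label{lem:env}
{\rm(a)} Let $K_0=(e-1)/\big((1-q)(1-e^{-\alpha})\big)$. Then $\Lambda_t(z)$ is non-decreasing in $t$, and $\exp(\Lambda_t(z)-K_0t)$ is a supermartingale.

\noindent{\rm(b)} Let $\ell_0$ be large enough in terms of $\alpha$, and let $\bar\rho$ be an $N$-periodic function with $\bar\rho_2\ge3\alpha$. Then the proportion of sites with $G(z)>2\ell_0$ is at most $\alpha^{-2}\av|\rho^{\ell_0}-\bar\rho|^2$.
\end{Lemma}

\begin{proof}
(a) A jump at $z-ie_2$, $i\ge0$, raises by one some of the sites $z-je_2$ with $j\le i$. All of these have height $H(z-ie_2)$. The jump therefore increases $e^{\Lambda(z)}$ by at most $(e-1)(1-e^{-\alpha})^{-1}e^{H(z-ie_2)+\alpha i}$. Multiply by the maximal rate $1/(1-q)$ and sum over $i$.

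(b) If $G(z)>2\ell_0$, then by \eqref{eq:G} there is $j\ge1$ with $H(z)-H(z-je_2)<2\alpha j-\ell_0$. Then
$$\sum_{i=1}^j\rho^{\ell_0}_2(z-ie_2)=H^{\ell_0}(z)-H^{\ell_0}(z-je_2)<2\alpha j .$$
So the mean of $|\rho^{\ell_0}-\bar\rho|^2$ over these $j$ sites exceeds $\alpha^2$. Now apply the maximal ergodic inequality to the vertical shift of the torus.
\end{proof}

Let $\bar\mu_N$ be the law of $H_t(z+\cdot)\in\Omega$ when $(z,t)$ is uniform in $[0,N)^2\times[0,Nt_*]$. The next proposition holds for \emph{arbitrary} initial conditions and any $t_*$.

\begin{Proposition}\label{pr:local}
Let $\cK\subset\cT$ be compact, with $\rho_2\ge2\alpha$ on $\cK$. Let $N\to\infty$ along a sequence on which $\bar\mu_N$ converges. There is $K_1=K_1(q,\alpha,\cK)$ such that for each $\epsilon\in(0,\frac12)$ there is $\kappa>0$ with the following property. Put
$$s=\kappa\ell,\qquad I=\{ie_1:|i|\le(1-\epsilon)\ell\},\qquad \Delta H=H_{t+s}-H_t.$$
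Call $(z,t)$ exceptional if $\rho^\ell(z)\in\cK$ and $G(z)\le\ell$ at time $t$, but one of the inequalities
$$
\max_{z+I}\Delta H\le K_1s,\qquad\Big|\frac1{|I|}\sum_{z+I}\Delta H-s\,v(\rho^\ell(z))\Big|\le K_1\epsilon s
$$
fails. Then the probability that a uniformly chosen $(z,t)$ is exceptional tends to $0$ as $N\to\infty$ and then $\ell\to\infty$.
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{th:hydro}]
Choose $\alpha$ with $\partial_2h\ge3\alpha$, and a compact neighborhood $\cK\subset\cT$ of the range of $\nabla h$ on which $\rho_2\ge2\alpha$. It suffices to argue along subsequences on which $\bar\mu_N$ converges. We may assume $H_0(0)=0$. By \eqref{eq:G} and Lemma \ref{lem:env}(a), $G/N$ is bounded, and $H_{Nt}(z)/N$ is bounded in $L^2$ uniformly in $z\in[0,N]^2$ and $t\le t_*$.

Below, $h$ and $g$ are evaluated at $(z/N,t)$, and $H,\Lambda,G,\rho^\ell$ at site $z$ and time $Nt$. Constants $K$ depend only on $q$ and $h$. Terms $o(1)$ vanish as $N\to\infty$, uniformly in $t$, with the other parameters fixed. Set
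$$
\cE_\ell(t)=\E\av|\rho^\ell-\nabla h|^2,\qquad Y(t)=\E\av\big[g\,(H/N-h)\big].
$$

\smallskip
\noindent\emph{Step 1: the entropy bound.}
For a periodic $C^1$ vector field $f$, summation by parts gives
\begin{equation}\label{eq:ibp}
\E\av\big[f\cdot(\rho^\ell-\nabla h)\big]=-\E\av\big[(\dv f)(H/N-h)\big]+o(1).
\end{equation}
The free energy does not increase in time, and $\int\sigma(\nabla h)$ is constant by Lemma \ref{lem:pde}. So the free energy at time $Nt$ is at most $N^2(\int\sigma(\nabla h(\cdot,t))+o(1))$. Proposition \ref{pr:free}(a) with $\bar\rho=\nabla h$, together with \eqref{eq:ibp} for $f=\nabla\sigma(\nabla h)$, yields for every $\ell$
\begin{equation}\label{eq:EY}
c_0\,\cE_\ell(t)\le Y(t)+\epsilon_\ell+o(1).
\end{equation}

\smallskip
\noindent\emph{Step 2: the current.}
Fix $\epsilon$ and a large $\ell_0$. Take $\ell\ge2\ell_0$, and let $s$ and $I$ be as in Proposition \ref{pr:local}. With $\Delta\Lambda=\Lambda_{Nt+s}-\Lambda_{Nt}$, define
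$$
\cR=\frac1{s|I|}\sum_{z+I}\Delta\Lambda-v(\nabla h)-\nabla v(\nabla h)\cdot(\rho^\ell-\nabla h).
$$
We claim that for $0\le t_0\le t_1\le t_*$,
\begin{equation}\label{eq:R}
\int_{t_0}^{t_1}\E\av|\cR|\,dt\le K\int_{t_0}^{t_1}(\cE_\ell+\cE_{\ell_0})\,dt+K\epsilon+\epsilon'_\ell+o(1),
\end{equation}
where $\epsilon'_\ell\to0$ as $\ell\to\infty$ with $\epsilon$ and $\ell_0$ fixed.

By Lemma \ref{lem:env}(a), we may replace $\Delta\Lambda/s$ by its minimum with $2K_0$, at a cost in $L^1$ that vanishes as $\ell\to\infty$. After this replacement, $|\cR|\le K$. The event $\rho^\ell\notin\cK$ has average probability at most $K\cE_\ell$. The event $G>2\ell_0$ has average probability at most $K\cE_{\ell_0}$, by Lemma \ref{lem:env}(b). Exceptional points contribute $\epsilon'_\ell+o(1)$.

At all other points, both inequalities of Proposition \ref{pr:local} hold. At a site of $z+I$, the increments $\Delta\Lambda$ and $\Delta H$ differ by at most $2\ell_0$, unless $G>2\ell_0$ there at one of the two times. In that case they differ by at most $Ks$, and Lemma \ref{lem:env}(b) bounds the frequency of such sites. What remains is the Taylor remainder of $v$ between $\nabla h$ and $\rho^\ell\in\cK$, which is at most $K|\rho^\ell-\nabla h|^2$. This proves \eqref{eq:R}.

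\smallskip
\noindent\emph{Step 3: a short time interval.}
Suppose that $\max_z|H/N-h|\to0$ in probability at some time $t_0$. Let $t\in[t_0,t_0+\delta_0]$, $t\le t_*$, where $\delta_0$ will be chosen depending only on $q$ and $h$.

By \eqref{eq:G}, $\max_zG/N\to0$ in probability at time $t_0$. Both $\Lambda$ and $H$ increase in time. So Lemma \ref{lem:env}(a) and a union bound show that, with probability tending to one, $\max_zG\le3K_0\delta_0N$ throughout the interval. Lemma \ref{lem:env}(b) then gives
\begin{equation}\label{eq:Gsmall}
\E\av G/N\le K\delta_0\,\cE_{\ell_0}(t)+o(1).
\end{equation}

Let $X(t)=\E\av[g\,(\Lambda/N-h)]$, so that $X(t_0)=o(1)$. We have $\Delta\Lambda\ge0$ and $\E\Delta\Lambda\le K_0s$. Integrating the difference quotient of $X$ with step $s/N$, we get
$$
X(t)=\int_{t_0}^t\E\av\big[g\,(\Delta\Lambda/s-v(\nabla h))+\partial_tg\,(\Lambda/N-h)\big]+o(1).
$$
Since $g$ is $C^1$, we may average $\Delta\Lambda$ over $z+I$. In the last term, write $\Lambda=H+G$ and use Lemma \ref{lem:pde} and \eqref{eq:ibp} with $f=g\nabla v(\nabla h)$. The result is
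$$
X(t)=\int_{t_0}^t\E\av\big[g\,\cR+\partial_tg\;G/N\big]+o(1).
$$
Now $Y=X-\E\av[gG/N]$. Combining \eqref{eq:R}, \eqref{eq:Gsmall} and \eqref{eq:EY}, we obtain
$$
Y(t)\le K\delta_0Y(t)+K\int_{t_0}^tY+K(\epsilon+\epsilon_{\ell_0}+\epsilon_\ell+\epsilon'_\ell)+o(1).
$$
Choose $\delta_0$ with $K\delta_0\le\frac12$ and apply Gronwall's lemma. Let $N\to\infty$, then $\ell\to\infty$, then $\ell_0\to\infty$ and $\epsilon\to0$. We find $\limsup_N\sup_tY(t)\le0$. By \eqref{eq:EY},
\begin{equation}\label{eq:Esmall}
\limsup_N\ \sup_t\ \cE_\ell(t)\le\epsilon_\ell/c_0\qquad\text{for every }\ell .
\end{equation}

Since $H/N-h$ is uniformly Lipschitz in $z/N$, \eqref{eq:Esmall} and the Poincar\'e inequality show that its oscillation tends to $0$ in probability. Its spatial mean also tends to $0$. Indeed, the increment of $\av(\Lambda/N-h)$ between $t_0$ and $t$ equals
$$\int_{t_0}^t\av\big[\cR+\nabla v(\nabla h)\cdot(\rho^\ell-\nabla h)\big]$$
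up to $o(1)$ in $L^1$. This integral and $\av G/N$ are small in $L^1$ by \eqref{eq:R}, \eqref{eq:Gsmall} and \eqref{eq:Esmall}. So the assumption made at time $t_0$ holds at time $t$.

\smallskip
Finitely many repetitions of Step 3 cover $[0,t_*]$. The convergence is uniform in $t$ because $H$ is non-decreasing in time and $h$ is continuous. The remaining assertions are \eqref{eq:Esmall} and the free energy bound in Step 1.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:typical}]
Suppose the statement fails. Then for each $k$ there are $\delta_k\le1/k$ and infinitely many $N$ with $\pi(\text{bad}\mid\mathcal O_{\delta_k})>e^{-N^2/k}$. By Proposition \ref{pr:free}(b), we can choose among them $N_k\to\infty$ such that the bad part of $\mathcal O_{\delta_k}$ has total weight at least $\exp\{-N_k^2(\int\sigma(\nabla h(\cdot,0))+2/k)\}$. Conditioning $\pi$ on these sets gives a local equilibrium supported on bad configurations. This contradicts Theorem \ref{th:hydro}.
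\end{proof}

\section{The dynamics on a cylinder}\label{sec:cyl}

Fix $\rho\in\cT$ and $\xi=\xi(\rho)$. Consider rows on a ring of $L$ sites, with $M=\lfloor\rho_1L\rfloor$ particles and $n=L-M$ holes. We identify rows that differ by a translation, so that a row $x$ is given by its gaps $(A_1,\dots,A_M)$. Let $x^p$ be the row in which particle $p$ has stepped to the right. For a row $x'$ interlacing above $x$, put
$$
T(x,x')=\prod_{p=1}^Me^{\xi C_p}\frac{(q)_{B_p+C_p}}{(q)_{B_p}(q)_{C_p}},\qquad\omega(x)=\prod_{p=1}^M\frac1{(q)_{A_p(x)}} .
$$
Here $A_p(x)=B_p+C_p$ and $A_p(x')=B_p+C_{p+1}$. The adjoint of $T$ in $\ell^2(\omega)$ is therefore
$$
T^*(x',x)=\prod_pe^{\xi C_p}\frac{(q)_{A_p(x')}}{(q)_{B_p}(q)_{C_p}} .
$$

\subsection{The top eigenvector}
The construction below is the Bethe ansatz of \cite{vD,Korff}, and its large $L$ limit goes back to \cite{LL,YY}. We include the argument because we need to identify the positive eigenvector.

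\begin{Lemma}\label{lem:bethe}
There are a positive function $\psi$ of the gaps, invariant under cyclic relabeling, and numbers $\tau,V_L>0$ such that
$$
T\psi=T^*\psi=\tau\psi,\qquad e^{-\xi}\sum_p(1-q^{A_p})\psi(x^p)=V_L\,\psi(x).
$$
As $L\to\infty$, we have $L^{-1}\log\tau\to\xi\rho_2-\sigma(\rho)$ and $V_L/L\to v(\rho)$.
\end{Lemma}

\begin{proof}
Let $\varphi(\theta)=2\pi\int_0^\theta P$, and consider the equations
\begin{equation}\label{eq:bethe}
M\theta_j+\sum_{k=1}^n\varphi(\theta_j-\theta_k)=2\pi\Big(j-\frac{n+1}2\Big),\qquad1\le j\le n .
\end{equation}
They describe the critical point of a uniformly convex function. So they have a unique solution, which is continuous in $q$ and satisfies $\theta_{n+1-j}=-\theta_j$. The function $\Gamma_L(\theta)=\theta+M^{-1}\sum_k\varphi(\theta-\theta_k)$ is increasing, with $\Gamma_L(\pi)=\pi(1+n/M)$. Hence $-\pi<\theta_1<\dots<\theta_n<\pi$.

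Put $\zeta_j=e^{i\theta_j}$. For $k\in\Z^n$ let $R_k$ be the sum, over all permutations of the $\zeta_j$, of
$$\zeta_1^{k_1}\cdots\zeta_n^{k_n}\prod_{i<j}\frac{\zeta_i-q\zeta_j}{\zeta_i-\zeta_j}.$$
These numbers are real, because the set of the $\zeta_j$ is closed under conjugation. They satisfy
\begin{equation}\label{eq:rules}
R_{\dots,a,a+1,\dots}=q\,R_{\dots,a+1,a,\dots},\qquad R_{k_1,\dots,k_n}=R_{k_n+M,k_1,\dots,k_{n-1}} .
\end{equation}
The first rule holds because $(\zeta_i-q\zeta_{i+1})(\zeta_{i+1}-q\zeta_i)/(\zeta_i-\zeta_{i+1})$ is antisymmetric. The second holds term by term, by \eqref{eq:bethe} and the identity $e^{i\varphi(\theta_j-\theta_k)}=(\zeta_j-q\zeta_k)/(\zeta_k-q\zeta_j)$.

Give a hole in gap $p$ the coordinate $-p$. List $n$ consecutive holes as $k_1\ge\dots\ge k_n\ge k_1-M$, and set $\psi(x)=R_k$. By the second rule, $\psi$ does not depend on the starting hole. Since $\prod_j\zeta_j=1$, it is invariant under relabeling. Start the list at the beginning of a gap, and expand
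$$
\prod_j(1+e^\xi\zeta_j)\,R_k=\sum_{\nu\in\{0,1\}^n}e^{\xi|\nu|}R_{k+\nu}.
$$
Reorder each $k+\nu$ by the first rule. The choices of $C_p$ holes among the $A_p$ holes of a gap then add up to a $q$-binomial coefficient, and the right side becomes $T\psi(x)$. So $T\psi=\tau\psi$ with $\tau=\prod_j|1+e^\xi\zeta_j|$. The same computation with $\zeta_j^{-1}$ gives $T^*\psi=\tau\psi$. The coefficient of $e^\xi$ in the expansion gives the remaining equation, with $V_L=(1-q)e^{-\xi}\sum_j\cos\theta_j$.

For $q=0$, $R_k$ is a Schur function at a geometric progression:
$$R_k=\prod_{i<j}\frac{\sin(\pi(k_i-k_j+j-i)/L)}{\sin(\pi(j-i)/L)}>0 .$$
For every $q$ we have $R_0=(q)_n/(1-q)^n\ne0$ \cite[III, (1.4)]{Mac}. At a first value of $q$ where positivity failed, $\psi$ would be a non-negative, non-zero eigenvector of an irreducible non-negative matrix. Such a vector is positive. Hence $\psi>0$ for all $q\in[0,1)$.

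Finally, take a subsequence along which $M^{-1}\sum_j\delta_{\theta_j}$ converges. Then $\Gamma_L$ converges in $C^1$ to some $\Gamma$ with $\Gamma'\ge1$. By \eqref{eq:bethe}, the limiting measure has density $\Gamma'/2\pi$ on an interval $[-\Theta,\Theta]$, where $\Gamma(\Theta)=\pi b<\Gamma(\pi)$ and $b=1/\rho_1-1$. Thus $\Theta<\pi$ and $\Gamma'=1+\mathsf P\Gamma'$, which means $\Gamma'=\chi$ and $\langle1\rangle=b$. The two limits now follow from \eqref{eq:sigmav}.
\end{proof}

Since $T^*T\psi=\tau^2\psi$ and $\psi>0$, the norm of $T$ in $\ell^2(\omega)$ is $\tau$. There are at most $2^L$ rows, and $1\le\omega\le e^{KL}$. Therefore
\begin{equation}\label{eq:entries}
\tau^k\le\sum_{x,x'}T^k(x,x')\le e^{KL}\tau^k .
\end{equation}

\subsection{A Poisson law for the current}
On a cylinder with rows $x^{(0)},\dots,x^{(k)}$, define
\begin{equation}\label{eq:picyl}
\pi_{\rm cyl}=\frac{\omega(x^{(0)})\,\psi(x^{(0)})\,\psi(x^{(k)})}{\tau^k\,\|\psi\|^2}\prod_{y=1}^kT(x^{(y-1)},x^{(y)}),
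\end{equation}
where the norm is that of $\ell^2(\omega)$. Under $\pi_{\rm cyl}$ the rows form a stationary Markov chain. The \emph{cylinder process} has the following dynamics. The bottom row jumps at rates
$$\mathcal L_0(x,x^p)=e^{-\xi}(1-q^{A_p})\,\psi(x^p)/\psi(x),$$
the particles of the other rows jump at rates $r$, and every jump pushes the stack above it.

The next lemma is a periodic version of the intertwining from which the model was built in \cite{BC}.

\begin{Lemma}\label{lem:poisson}
From any initial state, the number of jumps of the bottom row during $[0,s]$ is Poisson with mean $sV_L$. If the initial law is $\pi_{\rm cyl}$, the same holds for every row, with pushes counted as jumps.
\end{Lemma}

\begin{proof}
The total rate of $\mathcal L_0$ is the constant $V_L$, which gives the first statement. For the second, we show that each row is on its own a Markov chain with generator $\mathcal L_0$. A row evolves as a function of its initial state, its own clocks and the trajectory of the row below. By induction and the Markov property of $\pi_{\rm cyl}$, it is enough to treat two rows.

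Let $\mathcal L$ be the generator of the pair $(x,x')$. Given the upper row $x'$, the lower row initially has law $\Pi(x',x)=T^*(x',x)\psi(x)/(\tau\psi(x'))$. By the criterion of Rogers and Pitman \cite{RP}, it suffices to check that
\begin{equation}\label{eq:inter}
\sum_x\Pi(x',x)\,\mathcal L\big((x,x'),(\tilde x,\tilde x')\big)=\mathcal L_0(x',\tilde x')\,\Pi(\tilde x',\tilde x).
\end{equation}
There are three cases in which the two sides can be non-zero.

If $\tilde x'=(x')^p$ and $C_p>0$ after the move, then only $x=\tilde x$ contributes. With $r$ the rate of that jump,
$$\frac{T^*(\tilde x',\tilde x)}{T^*(x',\tilde x)}=\frac{e^\xi\,r}{1-q^{A_p(x')}},$$
which is \eqref{eq:inter}.

If $\tilde x'=(x')^p$ and $C_p=0$ after the move, then the move is a push, and only the $x$ with $x^p=\tilde x$ contributes. Before the move, $A_p(x)=B_p$ and $D_p=B_{p-1}$. Hence
$$\frac{T^*(\tilde x',\tilde x)}{T^*(x',x)}=\frac{1-q^{A_p(x)}}{1-q^{A_p(x')}},$$
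which is again \eqref{eq:inter}.

If $\tilde x'=x'$, divide by $\Pi(x',\tilde x)$ and use the distances of $(\tilde x,x')$. The left side of \eqref{eq:inter} becomes
$$
-V_L+\sum_p\frac{(1-q^{B_p+C_p+1})(1-q^{B_{p-1}})-(1-q^{B_p})(1-q^{B_{p-1}+C_p+1})}{1-q^{C_p+1}} .
$$
The $p$-th term equals $q^{B_p}-q^{B_{p-1}}$, so the sum vanishes.
\end{proof}

\section{Counting height functions}\label{sec:count}

In this section $\cK\subset\cT$ is compact. Constants $K$ depend on $q$, on $\cK$ and on the aspect ratios of the rectangles involved.

Let $R$ be a rectangle, with area $|R|$ and perimeter $|\partial R|$. Extend a height function $H$ on $R$ to $\Z^2$ by composing it with the nearest point projection onto $R$, and put $w_R(H)=\exp\sum_{z\in R}u(z,H)$. Any other extension changes $\log w_R$ by $O(|\partial R|)$. Changing the increments of $H$ at $k$ sites changes it by $O(k)$. We write $Z(\cdot)$ for the total weight of a set of height functions on $R$, counted modulo constants. We say that $H$ is \emph{$(\rho,d)$-flat} if $H(z)-\rho\cdot z$ has oscillation at most $d$ on $R$.

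\subsection{Gluing}
\begin{Lemma}\label{lem:glue}
Let $\rho\in\cK$ and $d\ge1$, and let $H,H'$ be $(\rho,d)$-flat on $R$. There is a $(\rho,2d)$-flat height function $H''$ that equals $H'$ on $\partial R$, and equals $H$ plus a constant at distance at least $Kd$ from $\partial R$.
\end{Lemma}

\begin{proof}
After adding a constant to $H$, both functions lie within $d$ of an affine function $a$ of slope $\rho$. Let $c$ be the minimum of $\rho_1$, $\rho_2$ and $1-\rho_1-\rho_2$ over $\cK$. With distances in the sup norm,
$$U^\pm=\big\lfloor a\pm\big(c\,\mathrm{dist}(\cdot,\partial R)-d-1\big)\big\rfloor$$
are height functions. Take $H''=\max\{\min(H',U^-),\ \min(H,U^+),\ \min(H,H')\}$.
\end{proof}

For fixed $H'$, the map $H\mapsto H''$ is at most $e^{Kd|\partial R|}$-to-one, and it changes the weight by at most the same factor.

For $\rho\in\overline\cT$ define
$$
S(\rho)=\lim_{\eta\downarrow0}\limsup_{\ell\to\infty}\ \ell^{-2}\log Z\big(H\text{ is }(\rho,\eta\ell)\text{-flat on }[0,\ell]^2\big).
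$$
This function is bounded, non-negative and upper semicontinuous.

It vanishes on $\partial\cT$. Indeed, a flat $H$ then has only $O(\eta\ell^2)$ edges of one of three kinds: $e_1$-edges with increment $1$, $e_2$-edges with increment $1$, or diagonal edges with increment $0$. The edges of that kind, together with the boundary values, determine $H$. Moreover, $u(z,H)\ne0$ requires an edge of each kind near $z$. So the total weight is at most $\exp\{O(\eta\log(1/\eta))\ell^2+O(\ell)\}$.

\begin{Lemma}\label{lem:ld}
{\rm(a)} Let $\rho\in\cK$ and $\eta>0$, and let $R$ be a fixed rectangle dilated by $\ell$. If $H'$ is $(\rho,\eta\ell)$-flat on $R$, then, uniformly in $H'$ as $\ell\to\infty$,
$$
Z\big(H=H'\text{ on }\partial R,\ H\text{ is }(\rho,2\eta\ell)\text{-flat}\big)\ge\exp\{|R|S(\rho)-(K\eta+o(1))\ell^2\}.
$$

\noindent{\rm(b)} Let $\Phi$ be continuous, and let the sum below run over height functions on $[0,\ell]^2$ modulo constants. Then
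$$
\limsup_{\ell\to\infty}\ \ell^{-2}\log\sum_Hw_{[0,\ell]^2}(H)\,e^{\ell^2\Phi(\rho^\ell(0))}\le\sup_f\Big[\int S(\nabla f)+\Phi\Big(\int\nabla f\Big)\Big],
$$
where $f$ ranges over Lipschitz functions on $[0,1]^2$ with gradient in $\overline\cT$.

\noindent{\rm(c)} $S=-\sigma$ on $\cT$. Moreover, there is $c_0>0$ such that
\begin{equation}\label{eq:quad}
S(\rho)+\Psi(\rho,\bar\rho)\le0\qquad\text{for all }\rho\in\overline\cT,\ \bar\rho\in\cK .
\end{equation}
\end{Lemma}

\begin{proof}
(a) Choose $\ell_1\ge1/\eta$ such that the $(\rho,\eta\ell_1)$-flat functions on a square of side $\ell_1$ have weight at least $\exp\{\ell_1^2(S(\rho)-\eta)\}$. Tile $R$ by such squares, up to a strip. In each square, glue an arbitrary flat function to the boundary values $\lfloor\rho\cdot z\rfloor$. The pieces form a $(\rho,K\ell_1)$-flat function on $R$, which we then glue to $H'$. Each of the two gluings loses a factor of at most $e^{K\eta\ell^2}$.

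(b) The admissible $f$ form a compact set modulo constants. So it suffices to fix $f$ and $\epsilon>0$, and to bound by $\exp\{\ell^2(\int S(\nabla f)+K\epsilon)\}$ the weight of the $H$ that lie within $\delta\ell$ of $\ell f(\cdot/\ell)$, for some $\delta>0$.

Almost every $x$ is a point of differentiability of $f$ and a Lebesgue point of $S(\nabla f)$. For such $x$, choose $\eta(x)$ for which the $\limsup$ defining $S(\nabla f(x))$ is within $\epsilon$ of its limit. On all small squares centered at $x$, the mean of $S(\nabla f)$ is within $\epsilon$ of $S(\nabla f(x))$, and $f$ minus its tangent plane oscillates by at most $\eta(x)/2$ times the side. By Vitali's theorem, finitely many disjoint squares of this kind cover all but $\epsilon$ of the area. For small $\delta$, each $H$ under consideration is flat on each of the dilated squares. The rest of the area contributes a factor of at most $e^{K\epsilon\ell^2}$.

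(c) Fix $\rho\in\cT$ and use the notation of Section \ref{sec:cyl}. Apply (a) on $[0,L]^2$ with boundary values
\begin{equation}\label{eq:plane}
H^\circ(z)=\lfloor Mz_1/L+\rho_2z_2\rfloor .
\end{equation}
The resulting functions extend periodically in $z_1$ and give terms of $T^L$. The sum of all their $C_p$ equals $\sum_{z_1}(H(z_1,L)-H(z_1,0))=\rho_2L^2+O(L)$. By \eqref{eq:entries} and Lemma \ref{lem:bethe}, we get $S(\rho)+\xi\rho_2\le\xi\rho_2-\sigma(\rho)$. So $S\le-\sigma$ on $\cT$.

By Lemma \ref{lem:hess}, there is $c_0>0$ such that $\Psi(\rho,\bar\rho)\le\sigma(\rho)$ for $\rho\in\cT$ and $\bar\rho\in\cK$. This gives \eqref{eq:quad} for $\rho\in\cT$. Since $S\ge0$, it also gives $\Psi\le0$, and hence \eqref{eq:quad} on $\partial\cT$, where $S=0$.

Conversely, every term of $T^L$ comes from a height function on $[0,L]^2$ whose mean horizontal slope is $M/L$. Use the lower bound in \eqref{eq:entries}, and (b) with $\Phi(\rho')=\nabla\sigma(\rho)\cdot(\rho'-\rho)$. Since $\partial_2\sigma(\rho)=\xi$, we get
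$$\max_{\rho'\in\overline\cT}\big[S(\rho')+\sigma(\rho)+\nabla\sigma(\rho)\cdot(\rho'-\rho)\big]\ge0 .$$
By \eqref{eq:quad}, the maximizer must be $\rho'=\rho$. Hence $S(\rho)\ge-\sigma(\rho)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:free}]
(a) By Lemma \ref{lem:ld}(b), \eqref{eq:quad} and Jensen's inequality,
$$\sum_Hw_{[0,\ell]^2}(H)\,e^{\ell^2\Psi(\rho^\ell(0),\bar\rho)}\le e^{o(\ell^2)} .$$
This is uniform in $\bar\rho\in\cK$, by equicontinuity. Now let $\mu$ be a law on height functions on any rectangle $R$. For every function $\Phi$ of $H$,
$$\sum_H\mu\log(\mu/w_R)\ge\E_\mu\Phi-\log\sum_Hw_Re^\Phi .$$
Fix a grid of squares of side $\ell$. Let $\Phi$ be the sum of $\ell^2\Psi(\rho^\ell(z),\bar\rho(z))$ over the squares $z+[0,\ell]^2\subset R$ of the grid. The last sum is bounded by the product of the corresponding sums over the squares, times $\exp\{K|R|/\ell+K\ell|\partial R|\}$. Averaging over the $\ell^2$ grids gives
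\begin{equation}\label{eq:static}
\sum_H\mu\log\frac\mu{w_R}\ge\sum_{z+[0,\ell]^2\subset R}\E_\mu\Psi(\rho^\ell(z),\bar\rho(z))-\epsilon_\ell|R|-K\ell|\partial R|,
\end{equation}
with $\epsilon_\ell\to0$ and constants that do not depend on the shape of $R$. Take $R=[0,N]^2$.

(b) Add to $Nh(z/N,0)$ a linear function of slope $o(1)$ so that its periods are exactly $m_1$ and $m_2$, and take the integer part. This gives $H'\in\Omega_N$. Divide the torus into $k^2$ squares of side $\ell=\lfloor N/k\rfloor$, up to a strip. On each of them $H'$ is $(\rho,K\ell/k)$-flat, where $\rho$ is a value of $\nabla h(\cdot,0)$ on that square. Apply Lemma \ref{lem:ld}(a) and (c) in each square. For large $k$ the resulting functions belong to $\mathcal O_\delta$. Let $N\to\infty$ and then $k\to\infty$.
\end{proof}

\subsection{Flat rows}
\begin{Lemma}\label{lem:row}
In the setting of Section \ref{sec:cyl}, every row $x$ of the function \eqref{eq:plane} satisfies $\psi(x)\ge e^{-o(L^2)}\|\psi\|$.
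\end{Lemma}

\begin{proof}
Sample $\pi_{\rm cyl}$ with $k+1$ rows and place it uniformly on the ring. The law $\mu$ of its height function on $R=[0,L]\times[0,k]$ is stationary in both directions. By \eqref{eq:picyl}, for fixed $L$ and $k\to\infty$,
$$\frac1{|R|}\sum_H\mu\log\frac\mu{w_R}\le-\frac{\log\tau}L+\xi\,\E\rho_2^\ell+\frac KL+o(1).$$
Compare this with \eqref{eq:static} for $\bar\rho\equiv\rho$, using $\E\rho_1^\ell=M/L$ and Lemma \ref{lem:bethe}. We get $\limsup_Lc_0\E|\rho^\ell-\rho|^2\le\epsilon_\ell$ for every $\ell$. So with probability at least $\frac12$, the height along a row is within $o(L)$ of an affine function of slope $\rho_1$. There are at most $2^L$ rows, so some such row $x^\circ$ has $\psi(x^\circ)\ge e^{-KL}\|\psi\|$.

Let $f$ and $f^\circ$ be the heights along $x$ and $x^\circ$, normalized so that $0\le f^\circ-f\le o(L)$. Then
$$(z_1,z_2)\mapsto\min\{f^\circ(z_1),\ f(z_1-z_2)+z_2\}$$
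is a height function. It equals $f$ on row $0$, and it equals $f^\circ$ on a row $j=o(L)$ because $\rho_1<1$. Hence
$$\psi(x)\ge\tau^{-j}\,T^j(x,x^\circ)\,\psi(x^\circ)\ge e^{-KjL}\psi(x^\circ).\qedhere$$
\end{proof}

\section{Local speed of growth}\label{sec:local}

We now prove Proposition \ref{pr:local}. Let $\bar\mu$ be the limit of $\bar\mu_N$. It is translation invariant. We first show, as in \cite{GPV}, that it has the Gibbs property, in the only form that we need.

\begin{Lemma}\label{lem:gibbs}
For every rectangle $R$ and every height function $H$ on $R$, the $\bar\mu$-probability of seeing $H$ on $R$ is at most
$$e^{K|\partial R|}\,w_R(H)\big/Z(H'=H\text{ on }\partial R).$$
\end{Lemma}

\begin{proof}
Let $\mu_t$ be the law at time $t$ and $f_t=\mu_t/\pi$. Use the inequality $a\log(b/a)\le(b-a)-(\sqrt b-\sqrt a)^2$ and the stationarity of $\pi$. This gives
$$
\frac d{dt}\cF(\mu_t)\le-\sum_{z,H}\pi(H)\,r(z,H)\Big(\sqrt{f_t(H^z)}-\sqrt{f_t(H)}\Big)^2 .
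$$
The total decrease of $\cF$ is at most $KN^2$, whatever the initial law.

Call a \emph{flip} the raising of a single site. Every flip that preserves \eqref{eq:height} is a move of the dynamics, with rate at least $1-q$, and it changes $w$ by a bounded factor. By the Cauchy--Schwarz inequality, the average over $z$ and $t\le Nt_*$ of
$$\sum_{H:\ H\to H^z\text{ is a flip}}\Big|\mu_t(H^z)-\frac{w(H^z)}{w(H)}\,\mu_t(H)\Big|$$
is $O(N^{-1/2})$. The change of $\sum_{z'}u(z',H)$ under a flip at a given site is a continuous function on $\Omega$. So, in the limit, a flip transforms $\bar\mu$ by the exponential of this change.

Two height functions on $R$ with the same boundary values are connected by flips and inverse flips inside $R$. Indeed, by taking their minimum we may assume $H\le H'$, and then $H$ can be flipped at a site of $\{H<H'\}$ that minimizes $3H(z)-z_1-z_2$. It follows that $\bar\mu(H')\ge e^{-K|\partial R|}\bar\mu(H)\,w_R(H')/w_R(H)$. Sum over $H'$.
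\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:local}]
Translate $(z,t)$ to the origin and normalize $H_0(0)=0$. Fix an integer $J\ge8/\alpha$ and put
$$R=[-\ell,\ell]\times[-J\ell,\ell].$$
Constants $K$ depend only on $q,\alpha,\cK$. Given $\epsilon$, we choose first $\kappa$ and then $\eta$ small. ``With high probability'' refers to $\ell\to\infty$, uniformly in large $N$ and in the initial configurations considered.

By the ergodic theorem and equicontinuity, for $\bar\mu$-almost every $H$ the functions $H(\ell\,\cdot)/\ell$ converge locally uniformly to a linear function. Fix a finite subset of $\cK$ that is sufficiently dense in terms of $\eta$. Outside an event of $\bar\mu$-probability $o(1)$, the condition $\rho^\ell(0)\in\cK$ implies that $H_0$ is $(\rho,\eta\ell)$-flat on $R$ for some $\rho$ in this subset with $|\rho-\rho^\ell(0)|\le\eta$. It is therefore enough to consider one such $\rho$.

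\smallskip
\noindent\emph{Step 1: most flat configurations give the right current on the cylinder.}
Take $L=2\ell$ in Section \ref{sec:cyl}. Given a $(\rho,\eta\ell)$-flat $H$ on $R$, glue it to the boundary values \eqref{eq:plane} and extend the result periodically in $z_1$. We get a configuration $\tilde H$ on the cylinder with rows $-J\ell,\dots,\ell$. After adding a constant, it agrees with $H$ at distance at least $K\eta\ell$ from $\partial R$. By \eqref{eq:picyl} and Lemmas \ref{lem:bethe} and \ref{lem:row},
$$\pi_{\rm cyl}(\tilde H)\ge w_R(H)\exp\{|R|\sigma(\rho)-(K\eta+o(1))\ell^2\}.$$

Let $p(H)$ be the probability that, in the cylinder process started from $\tilde H$, the number of jumps of row $0$ during $[0,s]$ differs from $sV_L$ by more than $\epsilon sL$. By Lemma \ref{lem:poisson}, this deviation has probability at most $2e^{-\gamma\ell^2}$ when the process starts from $\pi_{\rm cyl}$. Here $\gamma>0$ depends on $\epsilon$ and $\kappa$, but not on $\eta$. Hence the set $\mathcal B$ of flat $H$ with $p(H)>1/\ell$ satisfies
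$$Z(\mathcal B)\le\exp\{-|R|\sigma(\rho)-(\gamma-K\eta-o(1))\ell^2\}.$$
By Lemma \ref{lem:gibbs} and Lemma \ref{lem:ld}(a) and (c),
$$\bar\mu(\mathcal B)\le\exp\{-(\gamma-K\eta-o(1))\ell^2\}.$$
This tends to $0$ if $\eta$ is small.

The events discarded so far depend on finitely many increments, so their $\bar\mu_N$-probabilities converge to their $\bar\mu$-probabilities. From now on we fix an initial configuration $H_0$ of the torus process that is flat on $R$, is not in $\mathcal B$, and has $G(0)\le\ell$. Let $\tilde H_t$ be the cylinder process started from the corresponding $\tilde H$.

\smallskip
\noindent\emph{Step 2: a priori bounds.}
We claim that, with high probability, both processes stay below $-3\ell$ on the bottom side of $R$ up to time $s$.

For the torus process, Lemma \ref{lem:env}(a) gives $\Lambda_s(0)\le2\ell$ with high probability if $2K_0\kappa\le1$. For $|i|\le\ell$ we then have
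$$H_s(ie_1-J\ell e_2)\le\ell+\Lambda_s(0)-\alpha J\ell\le-5\ell .$$

For the cylinder process, the initial heights on the bottom side are at most $(2-2\alpha J)\ell$. By the first part of Lemma \ref{lem:poisson}, the mean increment along that row is at most $\ell$ with high probability, if $\kappa$ is small. The increments at two sites of a row differ by at most $L$. So the heights on the bottom side stay below $a_*=(5-2\alpha J)\ell\le-11\ell$.

As long as this holds, jumps of the bottom row do not change $\max(\tilde H,a_*)$. For $z$ in row $0$ with $|z_1|\le\ell$, the proof of Lemma \ref{lem:env}(a) then applies to
$$\log\sum_{0\le j<J\ell}\exp\big\{\max(\tilde H_t(z-je_2),a_*)+\alpha j\big\}.$$
This quantity is at least $\tilde H_t(z)$. At time $0$ it is at most $\tilde H_0(z)+2\eta\ell+\log(J\ell)$, because $\rho_2\ge2\alpha$ and $a_*+\alpha J\ell\le-3\ell$. If $2\eta<K_0\kappa$, we conclude that with high probability
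\begin{equation}\label{eq:apriori}
0\le\tilde H_s(z)-\tilde H_0(z)\le3K_0s\qquad\text{for all $z$ in row }0 .
\end{equation}

\smallskip
\noindent\emph{Step 3: coupling.}
Let $R^-=\{z:|z_1|<\ell,\ -J\ell<z_2\le0\}$. At each $z\in R^-$ where the two heights agree, let the two processes jump together at the smaller of their two rates. All other jumps occur separately.

Call a pair $(z,a)\in\Z^2\times\Z$ with $-J\ell\le z_2\le0$ a \emph{discrepancy} if
$$\min(H(z),\tilde H(z))<a\le\max(H(z),\tilde H(z)).$$
Say that it is \emph{counted} if $z\in R^-$ and $a>-3\ell$. With $\delta=\epsilon/(4J)$, put
$$
\lambda(z,a)=\delta|z_2|-\big(|z_1|-(1-\epsilon)\ell\big)_+-(-\ell-a)_+,\qquad W=\sum_{\text{counted discrepancies}}e^{\beta\lambda},
$$
where $\beta=\beta(q)>0$ is chosen so that $e^{3\beta}\bar q<1$. The function $\lambda$ is $3$-Lipschitz in the sup norm. It is at most $-\epsilon\ell/2$ if $|z_1|\ge(1-\epsilon/4)\ell$ or if $a\le-2\ell$. For small $\eta$, every initial discrepancy is of one of these two kinds. So $W_0\le K\ell^3e^{-\beta\epsilon\ell/2}$.

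Let $\vartheta$ be the first time that one of the processes exceeds $-3\ell$ on the bottom side of $R$. Before $\vartheta$, every uncounted discrepancy has $\lambda\le-\epsilon\ell/2$. A jump at a site outside $R^-$ can affect $R^-$ only through the bottom side, so before $\vartheta$ it creates no counted discrepancy. A joint jump creates no discrepancy at all, since it replaces both heights by their maximum with the same number.

Now suppose that only one process jumps at $z\in R^-$, to height $a$. The new discrepancies are among the $(z+je_2,a)$ with $j\ge0$. They add at most $e^{\beta\lambda(z,a)}/(1-e^{-\beta\delta})$ to $W$. Let $k$ be the distance from $(z,a)$ to the nearest discrepancy. The rate of such a jump is at most $K\bar q^{\,k}$. Indeed, if the two heights at $z$ differ, then $k\le1$. If they agree, the rate is the difference of the two values of $r$, and the two height functions agree on rows $z_2$ and $z_2-1$ up to distance $k-2$ from $z$.

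We have $\bar q^{\,k}e^{\beta\lambda(z,a)}\le(e^{3\beta}\bar q)^ke^{\beta\lambda'}$, where $\lambda'$ is the value of $\lambda$ at the nearest discrepancy. Sum over the at most $K\ell^2$ possible jumps, separating those whose nearest discrepancy is counted from the others. Before $\vartheta$, the drift of $W$ is at most
$$\frac K\delta\big(W+\ell^2e^{-\beta\epsilon\ell/2}\big).$$
By Gronwall's lemma,
$$\E[W_s;\ s<\vartheta]\le K\ell^3\exp\{K\kappa\ell/\delta-\beta\epsilon\ell/2\}.$$
This tends to $0$ if $\kappa$ is small in terms of $\epsilon$. On $I$ both heights are at least $-\ell$, so a discrepancy there is counted and has $\lambda=0$. Together with Step 2, this shows that $H_s=\tilde H_s$ on $I$ with high probability.

\smallskip
\noindent\emph{Conclusion.}
The number of jumps of row $0$ on the cylinder is the sum of $\tilde H_s-\tilde H_0$ over the $L$ sites of that row. Since $H_0\notin\mathcal B$ and $V_L/L\to v(\rho)$, the mean of these increments is within $2\epsilon s$ of $sv(\rho)$ with high probability. By \eqref{eq:apriori}, restricting the mean to $I$ changes it by at most $K\epsilon s$. On $I$ the increments are those of the torus process, and they are at most $3K_0s$. Finally, $|v(\rho)-v(\rho^\ell(0))|\le\epsilon$ for small $\eta$. This gives both inequalities of the proposition, and the proof of Theorem \ref{th:hydro} is complete.
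\end{proof}

\begin{thebibliography}{99}
\bibitem{BIK} N. M. Bogoliubov, A. G. Izergin, N. A. Kitanine, \emph{Correlation functions for a strongly correlated boson system}, Nucl. Phys. B {\bf 516} (1998), 501--528.
\bibitem{BC} A. Borodin, I. Corwin, \emph{Macdonald processes}, Probab. Theory Relat. Fields {\bf 158} (2014), 225--400.
\bibitem{BCF} A. Borodin, I. Corwin, P. L. Ferrari, \emph{Anisotropic $(2+1)$d growth and Gaussian limits of $q$-Whittaker processes}, arXiv:1612.00321.
\bibitem{BCT} A. Borodin, I. Corwin, F. L. Toninelli, \emph{Stochastic heat equation limit of a $(2+1)$d growth model}, arXiv:1601.02767.
\bibitem{BF} A. Borodin, P. L. Ferrari, \emph{Anisotropic growth of random surfaces in $2+1$ dimensions}, Comm. Math. Phys. {\bf 325} (2014), 603--684.
\bibitem{BT} A. Borodin, F. L. Toninelli, \emph{Two-dimensional anisotropic KPZ growth and limit shapes}, J. Stat. Mech. (2018), 083205.
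\bibitem{CKP} H. Cohn, R. Kenyon, J. Propp, \emph{A variational principle for domino tilings}, J. Amer. Math. Soc. {\bf 14} (2001), 297--346.
\bibitem{CT} I. Corwin, F. L. Toninelli, \emph{Stationary measure of the driven two-dimensional $q$-Whittaker particle system on the torus}, arXiv:1509.01605.
\bibitem{Daf} C. M. Dafermos, \emph{The second law of thermodynamics and stability}, Arch. Rational Mech. Anal. {\bf 70} (1979), 167--179.
\bibitem{vD} J. F. van Diejen, \emph{Diagonalization of an integrable discretization of the repulsive delta Bose gas on the circle}, arXiv:math-ph/0604029.
\bibitem{GPV} M. Z. Guo, G. C. Papanicolaou, S. R. S. Varadhan, \emph{Nonlinear diffusion limit for a system with nearest neighbor interactions}, Comm. Math. Phys. {\bf 118} (1988), 31--59.
\bibitem{KP} R. Kenyon, I. Prause, \emph{Gradient variational problems in $\mathbb R^2$}, Duke Math. J. {\bf 171} (2022).
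\bibitem{Korff} C. Korff, \emph{Cylindric versions of specialised Macdonald functions and a deformed Verlinde algebra}, Comm. Math. Phys. {\bf 318} (2013), 173--246.
\bibitem{LeT} M. Legras, F. L. Toninelli, \emph{Hydrodynamic limit and viscosity solutions for a 2D growth process in the anisotropic KPZ class}, arXiv:1704.06581.
\bibitem{Ler} V. Lerouvillois, \emph{Hydrodynamic limit of a $(2+1)$-dimensional crystal growth model in the anisotropic KPZ class}, arXiv:1910.01015.
\bibitem{LrT} V. Lerouvillois, F. L. Toninelli, \emph{Hydrodynamic limit for a 2D interlaced particle process}, arXiv:2003.08161.
\bibitem{LL} E. H. Lieb, W. Liniger, \emph{Exact analysis of an interacting Bose gas I}, Phys. Rev. {\bf 130} (1963), 1605--1616.
\bibitem{Mac} I. G. Macdonald, \emph{Symmetric Functions and Hall Polynomials}, 2nd ed., Oxford University Press, 1995.
\bibitem{OVY} S. Olla, S. R. S. Varadhan, H.-T. Yau, \emph{Hydrodynamical limit for a Hamiltonian system with weak noise}, Comm. Math. Phys. {\bf 155} (1993), 523--560.
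\bibitem{RS} N. Reshetikhin, A. Sridhar, \emph{Integrability of limit shapes of the six vertex model}, Comm. Math. Phys. {\bf 356} (2017).
\bibitem{Rez} F. Rezakhanlou, \emph{Continuum limit for some growth models II}, Ann. Probab. {\bf 29} (2001), 1329--1372.
\bibitem{RP} L. C. G. Rogers, J. W. Pitman, \emph{Markov functions}, Ann. Probab. {\bf 9} (1981), 573--582.
\bibitem{Sep} T. Sepp\"al\"ainen, \emph{Strong law of large numbers for the interface in ballistic deposition}, Ann. Inst. H. Poincar\'e Probab. Statist. {\bf 36} (2000), 691--736.
\bibitem{Ton1} F. L. Toninelli, \emph{A $(2+1)$-dimensional growth process with explicit stationary measures}, arXiv:1503.05339.
\bibitem{Ton2} F. L. Toninelli, \emph{$(2+1)$-dimensional interface dynamics: mixing time, hydrodynamic limit and Anisotropic KPZ growth}, arXiv:1711.05571.
\bibitem{TV} B. T\'oth, B. Valk\'o, \emph{Onsager relations and Eulerian hydrodynamic limit for systems with several conservation laws}, J. Stat. Phys. {\bf 112} (2003), 497--521.
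\bibitem{YY} C. N. Yang, C. P. Yang, \emph{Thermodynamics of a one-dimensional system of bosons with repulsive delta-function interaction}, J. Math. Phys. {\bf 10} (1969), 1115--1122.
\bibitem{Yau} H.-T. Yau, \emph{Relative entropy and hydrodynamics of Ginzburg--Landau models}, Lett. Math. Phys. {\bf 22} (1991), 63--80.
\bibitem{Zhang} X. Zhang, \emph{Domino shuffling height process and its hydrodynamic limit}, arXiv:1808.07409.
\end{thebibliography}

\end{document}
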